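\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Exact blow-up rates and profiles for the rotationally symmetric mean curvature flow in dimensions $n\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the first singularities of all closed hypersurfaces of revolution $\{r=u(x,t)\}\subset\R^{n+1}$ that move by mean curvature:
\[
u_t=\frac{u_{xx}}{1+u_x^2}-\frac{n-1}{u}.
\]
For some integer $k\ge2$, the quantity $(T-t)^{1-1/k}\max H$ has a finite positive limit at the singular time $T$. Hence the type II rates constructed by Angenent and Vel\'azquez in 1997 are the only ones in this class. We also find the exact profile at each singular point. The proof counts intersections with solitons selected by their tails, and uses a quantitative zero number argument to exclude contact of infinite order with the shrinking cylinder.

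\textbf{AMS (2020) Subject Classification}: 53E10, 35B44, 35B40, 35K93.
\end{abstract}

\section{Introduction}

Let $n\ge2$ and $d=n-1$. We write points of $\R^{n+1}$ as $(x,z)\in\R\times\R^n$ and put $r=|z|$. Let $M_0=\{r=u_0(x),\ a_0\le x\le b_0\}$ be a smooth closed hypersurface, with $u_0$ smooth and positive in $(a_0,b_0)$ and zero at the end points. Its mean curvature flow $M_t$ is smooth up to a maximal time $T<\infty$ and is described by
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
u_t=\dfrac{u_{xx}}{1+u_x^2}-\dfrac du & \text{in }\D=\{a(t)<x<b(t),\ 0\le t<T\},\\[3mm]
u(a(t),t)=u(b(t),t)=0, & 0\le t<T,\\[1mm]
u(x,0)=u_0(x), & a_0\le x\le b_0.
\end{array}\right.
\end{equation}
We call the two points of $M_t$ on the axis its \emph{tips}, and we set $u=0$ outside $\D$. The mean curvature is denoted by $H$ and the second fundamental form by $A$. The blow-up is of type I if $(T-t)^{1/2}|A|$ is bounded, and of type II otherwise.

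Type I neckpinches of surfaces of revolution were studied in \cite{Hu,DK,SS}. The general theory of \eqref{eq} is due to Altschuler, Angenent and Giga. They also confirmed the existence of the type II ``peanut'' predicted by Hamilton.

\begin{theoa}[Altschuler-Angenent-Giga 1995, \cite{AAG}]
The hypersurfaces $M_t$ remain graphs as in \eqref{eq}. For $\delta,t_0>0$, all derivatives of $u$ are bounded on $\{u\ge\delta,\ t\ge t_0\}$, so all singular points lie on the axis. The limit $U(x):=\lim_{t\to T}u(x,t)$ exists. For suitable $u_0$, the flow shrinks to a point without becoming convex, and the blow-up is of type II.
\end{theoa}

The peanut in Theorem A comes from a continuity argument, which gives no rate. Examples with known rates were then built by matched asymptotics.

\begin{theob}[Angenent-Vel\'azquez 1997, \cite{AV}]
For every integer $m\ge3$ there are solutions of \eqref{eq} whose curvature blows up like $(T-t)^{-1+1/m}$.
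\end{theob}

This leaves the question whether a general solution has a blow-up rate at all, and whether rates other than those of Theorem B occur. To our knowledge the question has remained open. We answer it without any further assumption on $u_0$.

\begin{theo}\label{thm1}
For every solution of \eqref{eq} there is an integer $k\ge2$ such that
\[
\lim_{t\to T}\,(T-t)^{1-1/k}\max_{M_t}H\quad\text{exists and belongs to }(0,\infty).
\]
\end{theo}

Theorem \ref{thm1} follows from a local description. Translate $x$ and $t$ so that a given singular point is at $x=0$ and the singular time is $t=0$. Let $H_*(t)$ be the maximum of $H$ on $M_t\cap\{|x|\le\rho_0\}$, with $\rho_0$ small and fixed. Let
\[
P_m(x,t)=\sum_{0\le 2j\le m}\frac{m!}{j!\,(m-2j)!}\,x^{m-2j}t^j
\]
be the backward self-similar solution of the heat equation with tail $x^m$.

\begin{theo}\label{thm2}
Exactly one of the following holds, where $\rho=|x|+\sqrt{|t|}\to0$ and $(x,t)\in\D$.
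\begin{itemize}
\item[(a)] $|t|^{-1/2}M_t$ converges smoothly to the round sphere of radius $\sqrt{2n}$.
\item[(b)] $\displaystyle \frac{u^2}{2d}=|t|+\frac{x^2+2t+o(\rho^2)}{4|\log\rho|}$, and $\displaystyle\lim_{x\to0}\frac{U(x)^2\,|\log|x||}{x^2}=\frac d2$.
\item[(c)] There are an integer $m\ge3$ and $c\ne0$ such that
\begin{equation}\label{exp}
\frac{u^2}{2d}=|t|+cP_m(x,t)+O(\rho^{m+1/5}).
\end{equation}
On a side of $0$ where $cx^m>0$ we have $U(x)^2/x^m\to2dc$. On a side where $cx^m<0$ we have $U=0$ near $0$.
\end{itemize}
In case (b), and in case (c) with $m$ even and $c>0$, we have $|t|^{1/2}H_*(t)\to\sqrt{d/2}$. In the remaining instances of (c),
\begin{equation}\label{rate}
\lim_{t\to0}|t|^{1-1/m}H_*(t)=\frac1{m|c|^{1/m}}.
\end{equation}
On each side where $cx^m<0$ there is then a tip at distance $(1+o(1))(|t|/|c|)^{1/m}$ from the origin, and the flow rescaled by $H_*$ at this tip converges smoothly to the bowl soliton of unit speed. Finally, if $u_0'$ changes sign $K_0$ times, then $m\le K_0+1$.
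\end{theo}

\begin{cor}\label{cor}
Suppose that $u_0'$ changes sign at most three times, as for a dumbbell with one neck. If $M_t$ shrinks to a point without becoming convex, then $(T-t)^{3/4}\max H$ has a finite positive limit.
\end{cor}

\begin{rem}
The logarithmic law in (b) is known, see \cite{AV,SX}; we include a short proof. For cylindrical singularities without symmetry, the decay towards the cylinder in the parabolic region is studied in \cite{SX,SWX}. In that setting decay faster than every power of $|t|$ remains a possible alternative, and the examples in \cite{HZ} show that local information cannot exclude it. The results of \cite{CHH,CHHW} list the possible limit flows at a neck singularity, but give no rate. For recent work on particular neckpinches and their stability see \cite{ADS,CDS,Ch}. What is new here is the exclusion of infinite order, the validity of \eqref{exp} up to the tips and the singular time for every solution, and \eqref{rate}.
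\end{rem}

We now explain the method. The closest model is the classification of blow-up for the one-dimensional semilinear heat equation by Herrero and Vel\'azquez \cite{HV}. In our problem the curvature is largest at the tips. They lie at distance $|t|^{1/m}$ from the singular point, far outside the parabolic region, and there \eqref{eq} degenerates. So linearization at the cylinder does not control the curvature.

Our starting point is an idea of Bai and Zhou \cite{BZ}, who built on Matano and Merle \cite{MM}. They show that the final profile of a Keller-Segel solution cannot oscillate by counting its intersections with a family of self-similar solutions. These are selected only by their tails, and are allowed to vanish at a finite distance. We apply this idea to translating solitons. Suppose that the singularity is not spherical, and put
\[
v=\frac{u^2}{2d}+t,\qquad Q_\rho=\{|x|\le\rho,\ -\rho^2\le t<0\},\qquad N(\rho)=\sup_{Q_\rho\cap\D}|v|.
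\]
The shrinking cylinder is $v=0$. For a bowl of speed $1/\beta$, the function $v$ has a linear tail of slope $\beta$. A bowl whose slope does not match that of the solution crosses it only once while both are still necks, so they cannot become tangent later. Thus the slope of the tail determines the speed of the tip. The same argument gives an estimate that holds up to the tips and the singular time.

\begin{prop}\label{lip}
There is $C$ such that $|v_x|\le CN(4\rho)/\rho$ in $Q_\rho\cap\D$ for all small $\rho$.
\end{prop}

This allows us to approximate $v$ by solutions of the heat equation on the whole of $Q_\rho$. The other ingredient is a quantitative form of the zero number argument. It converts the finiteness of the number of intersections with the cylinder into a lower bound, by means of the determinants of Karlin and McGregor \cite{KM}.

\begin{prop}\label{finite}
There is $C$ such that $N(\rho)\ge\rho^C$ for all small $\rho$.
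\end{prop}

Section 2 collects known results, identifies the tangent flows and proves Proposition \ref{finite}. Section 3 contains the proofs of Proposition \ref{lip} and of the main results. Constants may depend on the solution. For standard parabolic estimates we refer to \cite{L}.

\section{Preliminaries}

\subsection{Known results}

\begin{lem}[Angenent \cite{An}]\label{sturm}
Let $w$ solve a linear parabolic equation with smooth coefficients in a compact region $\{x_1(t)\le x\le x_2(t),\ t_1\le t\le t_2\}$, and let $w\neq0$ on the lateral boundary. For $t>t_1$, the function $w(\cdot,t)$ has finitely many zeros. The number of zeros and the number of sign changes are nonincreasing in $t$. The number of zeros drops across every time at which there is a multiple zero.
\end{lem}

The function $q=u_x$ satisfies
\begin{equation}\label{q}
q_t=\Big(\frac{q_x}{1+q^2}\Big)_x+\frac d{u^2}\,q ,
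\end{equation}
and $|q|$ is large near the tips. By Lemma \ref{sturm}, the number of critical points of $u(\cdot,t)$ is bounded for $t\ge T/2$, and $u_x(\cdot,t)$ changes sign at most $K_0$ times. Comparison with hyperplanes shows that $a$ is strictly increasing and $b$ is strictly decreasing. Also $u\le\max u_0$.

For $X\neq Y$ in $M_t$ put $Z(X,Y)=2\langle X-Y,\nu(X)\rangle/|X-Y|^2$, where $\nu$ is the outer normal.

\begin{lem}[Andrews-Langford-McCoy \cite{ALM}, Haslhofer-Kleiner \cite{HK}]\label{nc}
The functions $\sup_YZ$ and $\sup_Y(-Z)$ are viscosity subsolutions of the equation $\psi_t=\Delta\psi+|A|^2\psi$, which is solved by $H$. Suppose that $H>0$ and $\sup_Y|Z|\le CH$ near a singular point. Then every tangent flow at that point is a shrinking $S^j\times\R^{n-j}$ with $1\le j\le n$, and the convergence at negative times is smooth and of multiplicity one.
\end{lem}

\subsection{Tangent flows}

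The next lemma is essentially known. The comparison with catenoids goes back to \cite{AAG}.

\begin{lem}\label{tangent}
Let $x=0$ be a singular point. Then $(T-t)^{-1/2}M_t$ converges smoothly on compact sets, with multiplicity one, to the sphere of radius $\sqrt{2n}$ or to the cylinder $\{r=\sqrt{2d}\}$.
\end{lem}

\begin{proof}
{\bf Step 1. $H>0$ near the axis.} Fix $t_0\in(0,T)$ and $R>\max u_0$. Suppose that $H<0$ at some $(x_1,t_1)\in\D$ with $t_1\ge t_0$ and $u(x_1,t_1)\le\delta$. Let $r=w(x)$ be the catenoid tangent to $u(\cdot,t_1)$ at $x_1$. It is a stationary solution, and $w^d=\eps^d\sqrt{1+w'^2}$ for some $0<\eps\le\delta$. The interval $\{w\le R\}$ has length at most $2\eps\operatorname{arccosh}(R/\eps)$, which tends to $0$ with $\delta$. It contains $x_1\in[a(t_0),b(t_0)]\subset(a_0,b_0)$. So for small $\delta$, both $1/u_0$ and $u_0'$ are uniformly bounded on this interval, while $|w'|$ is large wherever $w=u_0$. Hence $u_0-w$ has exactly two zeros, both simple.

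Since $H<0$, the function $u(\cdot,t_1)-w$ has a strict local minimum at $x_1$, with value $0$. Moreover $u-w<0$ at the tips and where $w=R$. So $u(\cdot,t_1)-w$ has at least three zeros, contrary to Lemma \ref{sturm}.

Thus $H\ge0$ on $\{r\le\delta\}$ for $t\ge t_0$. As $M_t$ is analytic and closed, $H$ cannot vanish on an open subset of it. The strong maximum principle gives $H>0$ on $\{r<\delta\}$ for $t>t_0$. Away from the axis this includes $t=T$.

{\bf Step 2. Noncollapsing.} Fix $t_2\in(t_0,T)$. By Step 1 and Theorem A, $1/H$ and $\sup_Y|Z|$ are bounded on the parabolic boundary of $\{r\le\delta/2,\ t_2\le t<T\}$. By Lemma \ref{nc} and the maximum principle, $\sup_Y|Z|\le CH$ in this region. So the second part of Lemma \ref{nc} applies. Rotational symmetry leaves only the sphere and the cylinder around the $x$-axis. Their Gaussian densities differ, so the limit does not depend on the sequence of scales.
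\end{proof}

Step 2 also gives $|A|\le CH$ near the axis, so $H$ determines the type of the blow-up. If the limit is the sphere, then case (a) holds because $M_t$ is connected.

\emph{From now on the singular point is $(x,t)=(0,0)$ and the limit is the cylinder.} Rescaling by $\rho$ means replacing $u,v$ by $\rho^{-1}u(\rho x,\rho^2t)$, $\rho^{-2}v(\rho x,\rho^2t)$. By Lemma \ref{tangent},
\begin{equation}\label{cyl}
\rho^{-1}u(\rho x,\rho^2t)\to\sqrt{2d|t|}\quad\text{in }C^\infty_{loc}(\R\times(-\infty,0))\text{ as }\rho\to0 .
\end{equation}
We have $v_x=uu_x/d$. In $\D$, equation \eqref{eq} gives
\begin{equation}\label{lin}
v_t=\sigma v_{xx}+\mu v_x,\qquad \sigma=\frac1{1+u_x^2},\qquad \mu=-\frac{\sigma u_x}{u}.
\end{equation}
By \eqref{cyl}, the rescaled coefficients converge to $1$ and $0$ in $C^\infty_{loc}(\R\times(-\infty,0))$.

At a tip we have $v=t$. If a tip passes the position $x$ at a time $\tau(x)<0$, we extend $v$ by
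\[
v(x,t)=\tau(x)\qquad\text{for }\tau(x)\le t<0 .
\]
For small $\rho$ the bottom of $Q_\rho$ lies in $\D$. The extended $v$ is then continuous on $Q_\rho$, and $(x,t)\in\D$ if and only if $v(x,t)>t$. We write $\|\cdot\|_\rho$ for the supremum norm on $Q_\rho$, so that $N(\rho)=\|v\|_\rho$.

\begin{lem}\label{small}
$\eps(\rho):=N(\rho)/\rho^2\to0$ as $\rho\to0$.
\end{lem}

\begin{proof}
Fix a small $\delta>0$. By \eqref{cyl}, $v=o(\rho^2)$ for $|x|\le2\rho$ and $-\rho^2\le t\le-\delta\rho^2$. Consider the balls of radius $2\sqrt{n\delta}\,\rho$ centered at points with $|x|\le\rho$ and $r=5\sqrt{n\delta}\,\rho$. For small $\rho$ they lie outside the region enclosed by $M_{-\delta\rho^2}$. Their boundaries survive under the flow until $t=0$. By avoidance, $u\le5\sqrt{n\delta}\,\rho$ for $|x|\le\rho$ and $t\ge-\delta\rho^2$. There we obtain $-\delta\rho^2\le v\le C\delta\rho^2$.
\end{proof}

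\subsection{Zero number theory}

\begin{proof}[Proof of Proposition \ref{finite}]
Since $v<0$ near the tips, Lemma \ref{sturm} applies to \eqref{lin}. Using also \eqref{cyl}, choose $t_0<0$ with the following properties.
\begin{itemize}
\item $v(\cdot,t_0)$ has only simple zeros $z_1<\dots<z_K$ in $(a(t_0),b(t_0))$. The number $K$ is even.
\item If $t_0\le t<0$ and $|x|\le2\sqrt{|t|}$, then $(x,t)\in\D$, $\sigma\ge1/2$ and $|\mu|\sqrt{|t|}\le1$.
\end{itemize}
Let $\psi_i$ be a tent function of height $1$ with its peak at $z_i$. We take the intervals $J_i=\{\psi_i>0\}$ disjoint, compactly contained in $(a(t_0),b(t_0))$, and so short that $v(\cdot,t_0)$ is strictly monotone on each of them.

Fix $t_*\in(t_0,0)$ and put $\Omega=\{a(t)+\delta\le x\le b(t)-\delta,\ t_0\le t\le t_*\}$. For small $\delta$ we have $v<0$ on the lateral boundary of $\Omega$. Let $\Psi_i$ solve the linear equation \eqref{lin} in $\Omega$, with initial value $\psi_i$ and zero lateral values. Then $0\le\Psi_i\le1$. Put $\Psi_0=-v$ and
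\[
D(x_0,\dots,x_K,t)=\det\big(\Psi_i(x_j,t)\big)_{0\le j,i\le K},\qquad
D_0(x_1,\dots,x_K,t)=\det\big(\Psi_i(x_j,t)\big)_{1\le j,i\le K},
\]
with $D_0=1$ if $K=0$. We consider these functions for increasing tuples with $(x_j,t)\in\Omega$. Each vanishes when two points coincide, and solves
\begin{equation}\label{sum}
\partial_t w=\sum_j\big(\sigma(x_j,t)\partial_{x_j}^2+\mu(x_j,t)\partial_{x_j}\big)w .
\end{equation}

{\bf Step 1. $D\ge0$.} At $t=t_0$, $D_0$ is zero unless $x_j\in J_j$ for all $j$, and then it is positive. It vanishes on the lateral boundary. So $D_0\ge0$ by the maximum principle.

If $x_0$ is on the left boundary of $\Omega$, then $D=\Psi_0(x_0,t)D_0(x_1,\dots,x_K,t)\ge0$. If $x_K$ is on the right boundary, then $D=(-1)^K\Psi_0(x_K,t)D_0(x_0,\dots,x_{K-1},t)\ge0$.

Now let $t=t_0$. The function $\Psi_0$ has sign $(-1)^j$ between $z_j$ and $z_{j+1}$, where $z_0$ and $z_{K+1}$ denote the tips. If some $J_i$ contains none of the points, then $D=0$. Otherwise there are two cases. In the first, one point $x_j$ lies outside all the $J_i$. It is then between $z_j$ and $z_{j+1}$, and $D$ is a positive multiple of $(-1)^j\Psi_0(x_j)>0$. In the second, two points $x_{j-1}<x_j$ lie in $J_j$, and $D$ is a positive multiple of
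\[
(-1)^{j-1}\Big(\frac{\Psi_0}{\psi_j}(x_{j-1})-\frac{\Psi_0}{\psi_j}(x_j)\Big).
\]
This is positive. Indeed, $(-1)^{j-1}\Psi_0$ decreases on $J_j$ and vanishes at the peak of $\psi_j$, so its quotient by $\psi_j$ decreases. The maximum principle now gives $D\ge0$.

{\bf Step 2. A Harnack chain.} Put $t_l=4^{-l}t_0$, and let $Y_l$ be the point with $t=t_l$ and $x_j=\frac j{K+1}\sqrt{|t_l|}$. The initial value of $D$ does not depend on $t_*$ or $\delta$, and it is positive on a small cube. So $D$ dominates the solution of \eqref{sum} on that cube with the same initial value and zero lateral values, for a short time. The Krylov-Safonov Harnack inequality, along a fixed path, then gives $D(Y_1)\ge c_1>0$. The constant is independent of $t_*>t_2$ and of small $\delta$.

After rescaling by $\sqrt{|t_l|}$, the points $Y_l$ and $Y_{l+1}$ are joined by a fixed path. In a fixed neighborhood of this path, \eqref{sum} is uniformly parabolic with bounded coefficients. Hence $D(Y_{l+1})\ge c_2D(Y_l)$ whenever $t_{l+1}<t_*$, with $c_2>0$ independent of $l$, $t_*$ and small $\delta$. Expanding the determinant, we obtain
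\[
(K+1)!\,N(\sqrt{|t_l|})\ge D(Y_l)\ge c_1c_2^{\,l-1}.
\]
Since $t_*$ is arbitrary, this holds for all $l\geq1$. As $N$ is nondecreasing, the proposition follows.
\end{proof}

\section{Asymptotic profile for $n\ge2$}

\subsection{Comparison with translating solitons}

The bowl soliton \cite{AW} is the solution $x=t+f(r)$, where $f$ is smooth and even, $f(0)=0$, and $g=f'$ satisfies
\[
g'=(1+g^2)\Big(1-\frac{dg}r\Big),\qquad g(0)=0,\qquad g'(0)=\frac1n .
\]
Its mean curvature is $(1+g^2)^{-1/2}$, which is largest at the tip. For $r>0$,
\begin{equation}\label{g}
\frac rn\le g(r)\le\frac rd,\qquad \frac rd-g(r)\le\frac5r .
\end{equation}
Indeed, at a first point with $g=r/d$ we would have $g'=0<1/d$. So $g<r/d$, and then $(r^dg)'\ge r^d$ gives $g\ge r/n$. At a first point with $g=r/d-5/r$ we would have $g'\ge5d/r^2+5d/n^2>5/r^2+1/d$, which is again impossible.

For $\beta\neq0$ put
\[
\Phi_\beta=t-\beta x+\beta^2f(r/|\beta|),\qquad \varphi_\beta(x,t)=\Phi_\beta\big|_{r=u(x,t)}\quad\text{for }a(t)\le x\le b(t).
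\]
The level sets of $\Phi_\beta$ are all the translates along the axis of the bowl with velocity $1/\beta$. Let $\omega(s)=d\,g(s)/s$. By \eqref{g}, $\frac12\le\omega\le1$, $\omega(\infty)=1$, and
\begin{equation}\label{phi}
|\varphi_\beta-(v-\beta x)|\le C\beta^2\log\Big(2+\frac u{|\beta|}\Big),\qquad
\partial_x\varphi_\beta=\omega\Big(\frac u{|\beta|}\Big)v_x-\beta .
\end{equation}

\begin{lem}\label{steep}
Let $[x_1,x_2]\subset(a(t_1),b(t_1))$, let $I\subset(x_1,x_2)$ be an interval, and let $\varphi=\pm\varphi_\beta$. Consider times $t_1\le t<0$. Suppose that $\varphi(\cdot,t_1)$ is strictly decreasing on $[x_1,x_2]$. Suppose also that every value of $\varphi$ with $x\in I$ is smaller than every value with $x=x_1$, and larger than every value with $x=x_2$. Then $\varphi(\cdot,t)$ is nonincreasing on $I\cap[a(t),b(t)]$ for all $t\in[t_1,0)$.
\end{lem}

\begin{proof}
Put $e=D\Phi_\beta/|D\Phi_\beta|$. Since the level sets of $\Phi_\beta$ move by mean curvature, on $M_t$ we have
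\[
(\partial_t-\Delta_{M_t})\Phi_\beta=D^2\Phi_\beta(\nu,\nu)-D^2\Phi_\beta(e,e).
\]
As $|D\Phi_\beta|\ge|\beta|$, the right side is bounded by $C_\beta|\nabla^{M_t}\Phi_\beta|$. So $\varphi$ obeys the maximum and minimum principles on $M_t$. The tips are interior points of $M_t$ and need no boundary condition.

Suppose that $y_1<y_2$ lie in $I$ and $\varphi(y_1,t_2)<\kappa<\varphi(y_2,t_2)$. We work in the part of the rectangle $[x_1,x_2]\times[t_1,t_2]$ where $\varphi$ is defined. By the maximum principle, a path in $\{\varphi>\kappa\}$ joins $(y_2,t_2)$ to the bottom or a vertical side. Likewise a path in $\{\varphi<\kappa\}$ joins $(y_1,t_2)$ to the bottom or a vertical side. Run down the left side, along the bottom, and up the right side. By assumption, all points with $\varphi>\kappa$ come before all points with $\varphi<\kappa$. Hence the two paths cross, which is impossible.
\end{proof}

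\begin{proof}[Proof of Proposition \ref{lip}]
Rescale by $\rho$ and put $\eps=\|v\|_4$. This number is positive by Proposition \ref{finite} and small by Lemma \ref{small}. Interior estimates for \eqref{lin} give $|v_x(x,-4)|\le C_0\eps$ for $|x|\le2$.

Take $\beta=(C_0+5)\eps$. By \eqref{phi}, $\varphi_\beta(\cdot,-4)$ is strictly decreasing on $[-2,2]$. Since $u$ is bounded on $Q_2$, we also have $|\varphi_\beta+\beta x|\le2\eps$ there when $\eps$ is small. So Lemma \ref{steep} applies with $[x_1,x_2]=[-2,2]$, $I=[-1,1]$ and $t_1=-4$. It gives $\omega v_x\le\beta$, hence $v_x\le2\beta$ in $Q_1\cap\D$. The function $-\varphi_{-\beta}$ gives $v_x\ge-2\beta$ in the same way.
\end{proof}

The bound also holds for the extension of $v$. Indeed, let $\kappa$ be the principal curvature at a tip. Then $|v_x|\to1/(d\kappa)$ at the tip, so $\kappa>0$. The tip has speed $n\kappa$, and therefore $|\tau'|=1/(n\kappa)$ is smaller than this limit.

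\subsection{Asymptotic profile of $v$}

In $\D$ put $J=\frac1d\,u\arctan u_x$ and $G=\frac1d\,u_x\arctan u_x$, and let $J=G=0$ outside $\D$. By \eqref{eq}, $v_t=J_x-G$ in $\D$. At the tips $v$ is continuous and $J$ tends to $0$. Also $G\le C|u_x|$ is integrable. So in $Q_\rho$, in the sense of distributions,
\begin{equation}\label{weak}
v_t=J_x-G,\qquad\text{that is,}\qquad v_t-v_{xx}=F_x-G,\quad F:=J-v_x .
\end{equation}
Everywhere $G\ge0$ and $|J|,|F|\le|v_x|$. In $\D$ we have in addition
\begin{equation}\label{FG}
|F|\le|v_x|\,u_x^2,\qquad G\le C\min\{|u_x|,u_x^2\},\qquad u_x^2=\frac{d\,v_x^2}{2(v-t)} .
\end{equation}

\begin{lem}\label{approx}
For small $\rho$ there is a solution $h$ of the heat equation in the interior of $Q_{\rho/4}$ such that $|v-h|\le C\eps(\rho)^{1/4}N(\rho)$ there.
\end{lem}

\begin{proof}
Rescale by $\rho/4$ and put $\eps=\|v\|_4=16\eps(\rho)$. By Proposition \ref{lip}, $|v_x|\le C\eps$ in $Q_1$. Let $\zeta$ be the Duhamel integral, with the heat kernel of $\R$, of $(F\mathbf 1_{Q_1})_x-G\mathbf 1_{Q_1}$. Then $h=v-\zeta$ solves the heat equation in the interior of $Q_1$. It remains to show $|\zeta|\le C\eps^{5/4}$.

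For $t\le-2\eps$ we have $v-t\ge|t|/2$. By \eqref{FG}, $|F|\le C\eps^2$ and $G\le C\eps^2/|t|$. These times contribute at most $C\eps^2|\log\eps|$ to $\zeta$.

For $t\ge-2\eps$ we have $|F|\le C\eps$, which contributes at most $C\eps^{3/2}$. At these times $u\le C\sqrt\eps$ and $|u_x|\le C\eps/u$. Since $u(\cdot,t)$ has a bounded number of intervals of monotonicity,
\[
\int_{-1}^1G\,dx\le C\int_{-1}^1|u_x|\min\{1,\eps/u\}\,dx\le C\int_0^{C\sqrt\eps}\min\{1,\eps/r\}\,dr\le C\eps|\log\eps| .
\]
The heat kernel is at most $(t-s)^{-1/2}$, so this term contributes at most $C\eps^{3/2}|\log\eps|$.
\end{proof}

Let $\mathcal P_k$ be the span of $P_0,\dots,P_k$. A bounded solution of the heat equation in $Q_{\rho/4}$ is smooth up to $t=0$ away from the vertical sides. Its Taylor polynomial of parabolic degree $k$ at the origin belongs to $\mathcal P_k$. Apply this to $h-P$, where $P\in\mathcal P_k$. We find $P'\in\mathcal P_k$ such that
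\begin{equation}\label{improve}
\|v-P'\|_{\theta\rho}\le C_k\theta^{k+1}\|v-P\|_\rho+C_k\eps(\rho)^{1/4}N(\rho)\qquad\text{for all }0<\theta\le\tfrac18 .
\end{equation}

Define
\[
m=\sup\{\gamma:\ N(\rho)=O(\rho^\gamma)\}.
\]
By Lemma \ref{small} and Proposition \ref{finite}, $2\le m<\infty$. The next proof is a three-annulus argument in the manner of Simon \cite{Si}.

\begin{lem}\label{order}
The number $m$ is an integer. Every sequence $\rho\to0$ has a subsequence along which $v(\rho x,\rho^2t)/N(\rho)$ converges to $\pm P_m/\|P_m\|_1$. The convergence is uniform on each $Q_R$ and smooth on compact subsets of $\{t<0\}$. Moreover, there is $\rho_1>0$ such that
\begin{equation}\label{doubling}
N(R\rho)\le CR^{m+1}N(\rho)\qquad\text{for }1\le R\le\rho_1/\rho .
\end{equation}
\end{lem}

\begin{proof}
Let $k<\gamma<k+1$ with $k$ a positive integer. We claim that for some small $\theta$ and all small $\rho$,
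\begin{equation}\label{three}
N(\theta\rho)\ge\theta^\gamma N(\rho)\quad\Longrightarrow\quad N(\theta^2\rho)\ge\theta^\gamma N(\theta\rho).
\end{equation}
Use \eqref{improve} with $P=0$. If $\theta$ and then $\rho$ are small, the hypothesis gives $\|P'\|_{\theta\rho}\ge N(\theta\rho)/2$. Since $\mathcal P_k$ has finite dimension, $\|P'\|_{\theta^2\rho}\ge c_k\theta^k\|P'\|_{\theta\rho}$. Therefore
\[
N(\theta^2\rho)\ge\tfrac12c_k\theta^kN(\theta\rho)-\big(C_k\theta^{2k+2}+o(1)\big)N(\rho).
\]
As $N(\rho)\le\theta^{-\gamma}N(\theta\rho)$ and $k<\gamma<2k+2-\gamma$, this proves \eqref{three}.

There are now two alternatives. In the first, $N(\theta\rho)<\theta^\gamma N(\rho)$ for all small $\rho$. Then $N(R\rho)\le C_\gamma R^\gamma N(\rho)$ for $R\le1$, and so $\gamma\le m$. In the second, the opposite inequality holds at one small scale, and by \eqref{three} it persists along a geometric sequence of scales. Then $N(R\rho)\le C_\gamma R^\gamma N(\rho)$ for $1\le R\le\rho_\gamma/\rho$. In particular $N(\rho)\ge c_\gamma\rho^\gamma$, and so $\gamma\ge m$. Thus the first alternative holds if $\gamma<m$, and the second if $\gamma>m$. This gives \eqref{doubling}.

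By \eqref{doubling} and Lemma \ref{approx}, a subsequence of $v(\rho x,\rho^2t)/N(\rho)$ converges uniformly on each $Q_R$ to a solution $h$ of the heat equation with $\|h\|_1=1$. For noninteger $\gamma>1$ we have $\|h\|_R\le C_\gamma R^\gamma$, both when $R\ge1$, $\gamma>m$ and when $R\le1$, $\gamma<m$. The first bound shows that $h$ is a polynomial of parabolic degree at most $m$. The second shows that it has no terms of degree less than $m$. So $m$ is an integer and $h=\pm P_m/\|P_m\|_1$. Smooth convergence for $t<0$ follows from \eqref{lin}.
\end{proof}

\begin{theo}\label{vprofile}
If $m\ge3$, there is $c\neq0$ such that $\|v-cP_m\|_\rho\le C\rho^{m+1/5}$. If $m=2$, then
\[
\Big\|v-\frac{P_2}{4|\log\rho|}\Big\|_\rho=o\Big(\frac{\rho^2}{|\log\rho|}\Big).
\]
\end{theo}

\begin{proof}
{\bf Case 1. $m\ge3$.} Since $N(\rho)\le C\rho^{m-1/25}$, the last term in \eqref{improve} is at most $C\rho^{m+1/5}$. Put $E(\rho)=\min_{P\in\mathcal P_m}\|v-P\|_\rho$. For a small fixed $\theta$, \eqref{improve} gives
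\[
E(\theta\rho)\le\tfrac12\theta^{m+1/5}E(\rho)+C\rho^{m+1/5}.
\]
By iteration, $E(\rho)\le C\rho^{m+1/5}$. So the coefficients of $P_j$ in the minimizers at the scales $\rho$ and $\rho/2$ differ by at most $C\rho^{m+1/5-j}$. Summing over dyadic scales, we find $\Pi\in\mathcal P_m$ with $\|v-\Pi\|_\rho\le C\rho^{m+1/5}$. By the definition of $m$, $\Pi=cP_m$ with $c\ne0$.

{\bf Case 2. $m=2$.} Let $\Gamma=(4\pi|t|)^{-1/2}e^{-x^2/(4|t|)}$ and $y=x/\sqrt{|t|}$. Let $\chi(x)$ be a cutoff function with small support that equals $1$ near $0$. Put
\[
\alpha(t)=\frac12\int v\,\chi\,\Gamma_{xx}\,dx .
\]
Note that $\frac12\int P_2\Gamma_{xx}\,dx=1$. By Lemma \ref{order} and dominated convergence, $|\alpha(t)|$ is comparable to $\eps(\sqrt{|t|})$, and
\begin{equation}\label{neutral}
\frac{v(\rho x,\rho^2t)}{\rho^2\alpha(-\rho^2)}\to P_2\qquad\text{as }\rho\to0,
\end{equation}
in the sense stated there. By \eqref{doubling}, $|\alpha(t)|\ge c_0\sqrt{|t|}$. Since $\Gamma_{xx}$ solves the backward heat equation, \eqref{weak} gives, for almost every $t$,
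\begin{equation}\label{alpha}
|t|\,\alpha'=-\frac{|t|}2\int\big(F\,(\chi\Gamma_{xx})_x+G\,\chi\Gamma_{xx}\big)\,dx+o(\alpha^2).
\end{equation}

For $\rho\ge\sqrt{|t|}$ we have $|F|\le C\rho$ on $\{|x|\le\rho\}$ and $\int_{|x|\le\rho}G\,dx\le C\sup_{|x|\le\rho}u\le C\rho$. Summing over dyadic intervals, the region $|y|\ge|\alpha|^{-1/4}$ contributes $O(\exp(-|\alpha|^{-1/2}/8))=o(\alpha^2)$ to \eqref{alpha}.

In the region $|y|\le|\alpha|^{-1/4}$, \eqref{doubling} and Proposition \ref{lip} give
\[
|v|\le C|\alpha||t|(1+|y|)^3\le|t|/2,\qquad |v_x|\le C|\alpha|\sqrt{|t|}\,(1+|y|)^2 .
\]
By \eqref{FG}, $|F|\le C|\alpha|^3\sqrt{|t|}(1+|y|)^6$ and $G\le C\alpha^2(1+|y|)^4$. By \eqref{neutral}, $G/\alpha^2\to2y^2$ locally uniformly in $y$. As $|t|\int y^2\Gamma_{xx}\,dx=2$, we obtain $|t|\alpha'=-(2+o(1))\alpha^2$. Integration gives $\alpha(t)=(1+o(1))/(2|\log|t||)$, and the claim follows from \eqref{neutral}.
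\end{proof}

\subsection{Asymptotic profile of $H$}

We first treat points away from the tips.

\begin{lem}\label{neck}
There are $L_0$ and $C$ with the following property. Let $(x_0,t_0)\in\D$, with $\rho=|x_0|+\sqrt{|t_0|}$ small. Put $\lambda=N(12\rho)/\rho$ and $\bar u=u(x_0,t_0)$. If $\bar u\ge L_0\lambda$, then at this point
\[
\Big|\frac{\bar uH}d-1\Big|\le\frac{C\lambda}{\bar u}.
\]
\end{lem}

\begin{proof}
Put $\ell=\bar u/(4\sqrt d)$. By Lemma \ref{small}, $\ell\le\rho$. Proposition \ref{lip} gives $|J|\le|v_x|\le C\lambda$ in $Q_{3\rho}$. Let $|x-x_0|\le\ell$ and $t_0-\ell^2\le t\le t_0$. Test \eqref{weak} against a nonnegative mollifier of radius $\ell$ centered at $x$, and integrate from $t$ to $t_0$. Since $G\ge0$, we get $v(x,t)\ge v(x_0,t_0)-C\lambda\ell$. If $L_0$ is large, then
\[
v(x,t)-t\ge\frac{\bar u^2}{2d}-C\lambda\ell\ge\frac{\bar u^2}{4d}.
\]
So this parabolic neighborhood lies in $\D$, and there $u\ge\bar u/\sqrt2$ and $|u_x|\le C\lambda/\bar u$. The De Giorgi-Nash and Schauder estimates for \eqref{q} give $|u_{xx}(x_0,t_0)|\le C\lambda/\bar u^2$. The claim follows from
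\[
H=\frac d{u\,(1+u_x^2)^{1/2}}-\frac{u_{xx}}{(1+u_x^2)^{3/2}} .\qedhere
\]
\end{proof}

Next we determine the speed of a tip. After a reflection, we may consider the left one.

\begin{lem}\label{tip}
Suppose that $m\ge3$ and $cx^m<0$ for $x<0$. Then $|c||a(t)|^m/|t|\to1$ as $t\to0$. Put $p(t)=m|c||a(t)|^{m-1}$. Then the flows
\[
p(t)^{-1}\big(M_{t+p(t)^2s}-(a(t),0)\big),\qquad s\le0,
\]
converge smoothly on compact sets to the bowl $x=s+f(r)$. Moreover, $p(t)\max_{-\rho_0\le x\le0}H(\cdot,t)\to1$.
\end{lem}

\begin{proof}
Fix a small $x<0$. By Theorem \ref{vprofile}, $v(x,t)=cx^m(1+O(|x|^{1/5}))<0$ for $t$ near $0$. So $v(x,t)<t$ eventually, and the tip has passed $x$. Thus $\tau(x)=cx^m(1+O(|x|^{1/5}))$, which is the first claim. In particular $p=o(|a|)$ and $p^2=o(|t|)$.

{\bf Step 1. Comparison with two bowls.} Fix $\delta\in(0,\frac12)$. For $x_*<0$ put $\beta_\pm=(1\pm\delta)m|c||x_*|^{m-1}$. We claim that there is $\ell=\ell(\delta)\in(0,1)$ such that, for all small $|x_*|$,
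\begin{equation}\label{two}
g(u/\beta_+)\,u_x\le1\le g(u/\beta_-)\,u_x\quad\text{in }\D\cap\big\{|x-x_*|\le\tfrac12\ell|x_*|,\ t\ge-\ell^2x_*^2\big\}.
\end{equation}
Rescale by $|x_*|$ and put $\eps=|x_*|^{m-2}$. Then $\beta_\pm$ becomes $(1\pm\delta)m|c|\eps$. Also $v/\eps\to cP_m$ uniformly on $Q_2$, and in $C^1$ at the time $t=-\ell^2$. Note that $c\,\partial_xP_m(-1,0)=m|c|$. So \eqref{phi} gives, for $|x+1|\le\ell$ and $-\ell^2\le t<0$,
\begin{align*}
\eps^{-1}\varphi_{\beta_\pm}(x,t)&=\text{const}\mp\delta m|c|(x+1)+O(\ell^2)+o(1),\\
\eps^{-1}\partial_x\varphi_{\beta_\pm}(x,-\ell^2)&=\mp\delta m|c|+O(\ell)+o(1).
\end{align*}
Here $o(1)$ refers to $x_*\to0$ with $\ell$ fixed. Choose $\ell$ small compared with $\delta$. Then Lemma \ref{steep} applies to $\varphi_{\beta_+}$ and to $-\varphi_{\beta_-}$, with $[x_1,x_2]=[-1-\ell,-1+\ell]$ and $I=[-1-\ell/2,-1+\ell/2]$. Since $\partial_x\varphi_\beta=\beta\,(g(u/\beta)u_x-1)$ for $\beta>0$, this proves \eqref{two}.

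{\bf Step 2. Convergence to the bowl.} Take $x_*=a(t)$ and fix $L$. For $t'\in[t-Lp^2,t]$ we have $a(t')/a(t)\to1$ and $|t'|=o(x_*^2)$. By \eqref{two}, the part of $M_{t'}$ between the tip and $x=x_*+\frac12\ell|x_*|$ is a graph $x=X(r,t')$ with
\[
g(r/\beta_+)\le X_r\le g(r/\beta_-).
\]
Since $p=o(|x_*|)$, this graph covers $r\le Lp$ for $t$ near $0$. Letting $r\to0$, we see that the tip speed $nX_{rr}(0,t')$ lies in $[1/\beta_+,1/\beta_-]$. Now $\beta_\pm=(1\pm\delta)p(t)$, and $\delta$ is arbitrary. So the rescaled graphs converge locally uniformly to $s+f(r)$, with locally bounded gradients. By the interior estimates of Ecker and Huisken \cite{EH}, the convergence is smooth.

{\bf Step 3. The maximum of $H$.} For $a(t)<x\le0$ we have $\rho=|x|+\sqrt{|t|}\le C|t|^{1/m}$. So Theorem \ref{vprofile} gives
\[
\frac{u^2}{2d}=|t|-|c||x|^m+o(|t|),\qquad \frac{N(12\rho)}\rho\le Cp(t).
\]
Fix a large $L$. Where $u\ge Lp$, Lemma \ref{neck} gives $H\le C/(Lp)\le1/(2p)$. Where $u\le Lp$ we have $u^2=o(|t|)$, hence $x/a(t)\to1$. These points lie on the graph of Step 2. So $pH\le1+o(1)$ there, and $pH\to1$ at the tip.
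\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{tangent} we may assume that the tangent flow is the cylinder. The expansions in (b) and (c) are Theorem \ref{vprofile}. Letting $t\to0$ in them, and using Lemma \ref{tip}, we obtain the statements on $U$.

As $\rho=|x|+\sqrt{|t|}\to0$, we have
\[
v-t=(1+o(1))\Big(|t|+\frac{x^2}{4|\log\rho|}\Big)\qquad\text{or}\qquad v-t=(1+o(1))\big(|t|+|c||x|^m\big).
\]
The first formula holds in case (b). The second holds in case (c) on a side where $cx^m\ge0$. In both cases these points belong to $\D$, and $N(12\rho)/\rho=o(u)$. So Lemma \ref{neck} gives
\[
H=(1+o(1))\frac du\le(1+o(1))\sqrt{\frac d{2|t|}},
\]
with asymptotic equality at $x=0$. For $x$ bounded away from $0$ on such a side, $u$ is bounded below and $H$ is bounded. This proves the type I statement.

On a side where $cx^m<0$, Lemma \ref{tip} applies, and $p(t)=(1+o(1))m|c|^{1/m}|t|^{1-1/m}$. Since $m\ge3$, the quantity $1/p(t)$ is much larger than $|t|^{-1/2}$. This proves \eqref{rate} and the statements on the tips.

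Finally, $P_m(\cdot,-1)$ is a Hermite polynomial, with $m$ simple real zeros. By Lemma \ref{order}, $u_x(\cdot,t)$ changes sign at least $m-1$ times for $t$ near $0$. Hence $m\le K_0+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{cor}]
By Theorem \ref{thm2}, on each side of a singular point either $U>0$ or the hypersurface leaves before the singular time. So the singular points are isolated, and by compactness there are finitely many. Away from them the curvature is bounded. If \eqref{rate} occurs at none of them, take $k=2$. Otherwise take for $k$ the largest $m$ for which it occurs. This proves Theorem \ref{thm1}.

In the situation of Corollary \ref{cor}, case (a) is excluded because $M_t$ never becomes convex. Since $U\equiv0$, case (c) holds with $m$ even and $c<0$. As $3\le m\le K_0+1\le4$, we get $m=4$.
\end{proof}

\begin{rem}
By Theorem B, every $k\ge3$ occurs in Theorem \ref{thm1}, and the sphere gives $k=2$. So the list of rates is sharp. Our proofs of Propositions \ref{lip} and \ref{finite} use the order of points on the profile curve. They do not apply to flows without rotational symmetry, for which we make no claim.
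\end{rem}

\end{document}
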